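\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bz}{\bar\zeta}
\newcommand{\supp}{\operatorname{supp}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{definit}[theo]{Definition}
\newtheorem{corol}[theo]{Corollary}
\newcommand{\preuve}{\noindent\textit{Proof: }}

\title{Symplectic quasi-states on $\R^{2n}$ are linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on $\R^{2n}$, $n\geq2$, a monotone functional of finite mass
which is linear on Poisson commuting Hamiltonians is integration against a
measure. The same holds on the product of $\R^4$ with any symplectic manifold.
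This is an analogue of Gleason's theorem for classical mechanics. It is false
on the plane, and on every ball of finite radius.

As a consequence, on any symplectic manifold of dimension at least four, all
symplectic quasi-states are uniformly close to linear ones at small scales. On
a closed manifold of such dimension, a dispersion-free quasi-state which detects
a function with small support is the evaluation at a point.
\end{abstract}

\section{Statement of results}

\subsection{Poisson brackets and quasi-states}

Let $(M,\omega)$ be a connected symplectic manifold without boundary, and let
$C_c^\infty(M)$ be its space of compactly supported smooth functions, with the
uniform norm $\|\cdot\|$. The Hamiltonian vector field of $G$ is written $X_G$
and its flow $\phi_G^t$. Our sign convention is $\{F,G\}=dF(X_G)$, and we say
that $F$ and $G$ \emph{commute} if $\{F,G\}=0$.

Cardin and Viterbo \cite{CV} showed that commutativity survives uniform limits,
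and Humili\`ere \cite{H} extended this to the relations of any normed Lie
algebra. So commutativity belongs to $C^0$ geometry, and one can ask how much of
the structure of $C_c^\infty(M)$ it determines. The following notion, due to
Entov and Polterovich \cite{EP1}, makes the question precise.

\begin{definit}\label{def}
A \textnormal{symplectic quasi-state} on $M$ is a map
$\zeta:C_c^\infty(M)\to\R$ such that:
\begin{itemize}
\item $F\leq G$ implies $\zeta(F)\leq\zeta(G)$;
\item $\zeta(aF+bG)=a\zeta(F)+b\zeta(G)$ for all $a,b\in\R$, whenever $F$ and
$G$ commute;
\item its \textnormal{mass} $\sup\{\zeta(F)\,|\,0\leq F\leq1\}$ is at most $1$.
\end{itemize}
\end{definit}

When $M$ is closed one usually requires $\zeta(1)=1$. When $M$ is open, one may
start from a functional with $\zeta(1)=1$ defined on the functions that are
constant at infinity, or on all bounded functions. Its restriction to
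$C_c^\infty(M)$ satisfies Definition \ref{def}.

In quantum mechanics, Gleason's theorem \cite{G} says that a positive functional
which is linear on commuting observables is linear, provided that the
(finite dimensional) Hilbert space has dimension at least three. In classical
mechanics there are counterexamples. On surfaces they come from the work of
Aarnes \cite{A}. In higher dimensions, Floer theory produces them on $\CP^n$
\cite{EP1}, on many other closed manifolds \cite{EP2,U}, and on some open ones
\cite{L}. This is the ``anti-Gleason phenomenon'' of \cite{EPZ2}. The problem of
deciding which manifolds exhibit it goes back to \cite{EP1,EP2}; see the surveys
\cite{E,PR}. As far as we know, it was open for the standard phase space
$\R^{2n}$, $n\geq2$, and no symplectic manifold of positive dimension was known
to carry only linear quasi-states. Here is our main result.

\begin{theo}\label{main}
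Let $N$ be any symplectic manifold, open or closed, possibly a point. For every
symplectic quasi-state $\zeta$ on $N\times\R^4$, there is a Borel measure $\mu$
such that
$$\zeta(F)=\int F\,d\mu\quad\text{for all }F\in C_c^\infty(N\times\R^4).$$
\end{theo}

\begin{corol}\label{flat}
For $n\geq2$, every symplectic quasi-state on $\R^{2n}$ is linear.
\end{corol}

\medskip\noindent\textit{Remark 1.}
The corollary is sharp in two ways. It fails for $n=1$, as Gleason's theorem
fails in dimension two. It also fails in every dimension if $\R^{2n}$ is
replaced by an open ball. Both examples are recalled in Appendix \ref{examples}.

\medskip\noindent\textit{Remark 2.}
The closest earlier results exclude particular kinds of quasi-states. Dickstein
and Zapolsky \cite{DZ} proved that a construction of Aarnes gives no non-linear
symplectic quasi-state in dimension at least four. Dickstein \cite{D} proved
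that certain closed manifolds carry no symplectic quasi-state satisfying the
Poisson bracket inequality of \cite{EPZ1}. Theorem \ref{main} assumes nothing
beyond Definition \ref{def}: no such inequality, no invariance under Hamiltonian
diffeomorphisms, and no vanishing on displaceable sets. Analogues of Gleason's
theorem for finite dimensional Lie algebras are studied in \cite{EP3}.

\medskip\noindent\textit{Remark 3.}
The lower bounds of Entov, Polterovich and Zapolsky \cite{EPZ1} for the bracket
of $C^0$-perturbations of $F$ and $G$, which motivate Question 2 of \cite{H},
are expressed through the defect $|\zeta(F+G)-\zeta(F)-\zeta(G)|$. On
$\R^{2n}$, $n\geq 2$, this defect vanishes for every $\zeta$, although the
bracket is $C^0$-rigid there.

\medskip\noindent\textit{Remark 4.}
The proof uses no pseudo-holomorphic curves. We differentiate $\zeta$ at a
linear function $\xi$ on $\R^4$. Each way of writing $\xi$ as a sum of two
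commuting linear functions gives a functional equation for the derivative. From
these equations we deduce that the derivative is local, and then that it is
linear. Finally, it agrees with $\zeta$ on enough functions to force $\zeta$ to
be linear. The set function $\tau$ used below is Aarnes' \cite{A}. The way we
solve the functional equations, by taking mixed differences, is the one familiar
from the Darmois--Skitovich theorem in probability.

\medskip\noindent\textit{Question 1:}
Does Theorem \ref{main} hold on $N\times\R^2$ when $\dim N\geq2$? Does Corollary
\ref{flat} hold for functionals whose mass is only locally finite? Our proof
uses both the second factor $\R^2$ and the finiteness of the mass.

\subsection{Small scales}

Our method does not decide which closed manifolds carry non-linear quasi-states.
It does constrain all of them locally. Let $B_R$ denote the open Euclidean ball
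of radius $R$ centered at the origin.

\begin{theo}\label{local}
For every $n\geq2$ and $\eps>0$ there is $R>1$ with the following property. For
each symplectic quasi-state $\zeta$ on $B_R\subset\R^{2n}$ there is a Borel
measure $\mu$ such that
$$\Big|\zeta(F)-\int F\,d\mu\Big|\leq\eps$$
for all smooth $1$-Lipschitz functions $F$ supported in $B_1$.
\end{theo}

Dilations preserve commutativity, so the theorem applies to small balls in any
symplectic manifold, uniformly in $\zeta$. In one case the error can be removed.
A quasi-state on a closed manifold is called \emph{dispersion-free}, or simple,
if $\zeta(1)=1$ and $\zeta(F^2)=\zeta(F)^2$ for all $F$.

\begin{corol}\label{simple}
Let $M$ be a closed symplectic manifold of dimension at least four, with a
Riemannian metric. There is $r_0>0$ such that every dispersion-free symplectic
quasi-state on $M$ either is the evaluation at a point, or vanishes on all
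functions whose support has diameter less than $r_0$.
\end{corol}

\noindent\textit{Remark.}
For the quasi-states of \cite{EP1}, vanishing on functions with small support
comes from displaceability and Floer theory. The corollary shows that, for
dispersion-free quasi-states, it follows from the axioms alone. Both statements
of this subsection are false on surfaces (Appendix \ref{examples}).

\section{Proofs}

\subsection{Identities for symplectic quasi-states}

A quasi-state of mass zero vanishes identically, by monotonicity. After
multiplying by a constant, we may therefore assume until the end of Section
\ref{end} that $\zeta$ has mass $1$.

Given $F,G\in C_c^\infty(M)$, choose $\chi\in C_c^\infty(M)$ with values in
$[0,1]$ and equal to $1$ near both supports. It commutes with $G$, and
$|F-G|\leq\|F-G\|\chi$. Hence
\begin{equation}\label{lip}
|\zeta(F)-\zeta(G)|\leq\|F-G\|.
\end{equation}
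For an open set $U\subset M$, put
$$\tau(U)=\sup\{\zeta(F)\,|\,F\in C_c^\infty(U),\ 0\leq F\leq1\}.$$
This set function is monotone, and $\tau(M)=1$. It is continuous along
increasing unions, because supports are compact. Functions with disjoint
supports commute, so $\tau(U)+\tau(V)\leq1$ if $U\cap V=\emptyset$. In
particular, there are relatively compact open sets with $\tau$ arbitrarily close
to $1$, and open sets disjoint from them have small $\tau$.

\begin{lem}\label{proper}
Let $\Phi:M\to\R^k$ be a smooth proper map with commuting components. There is a
probability measure $\nu$ on $\R^k$ such that $\zeta(f\circ\Phi)=\int f\,d\nu$
for all $f\in C_c^\infty(\R^k)$, and $\nu(W)=\tau(\Phi^{-1}(W))$ for all open
sets $W$.
\end{lem}

\preuve The functions $f\circ\Phi$ have compact support and commute. So
$f\mapsto\zeta(f\circ\Phi)$ is a positive linear functional, given by a measure
$\nu$. If $f\in C_c^\infty(W)$ has values in $[0,1]$, then
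$\zeta(f\circ\Phi)\leq\tau(\Phi^{-1}(W))$. Conversely, any
$F\in C_c^\infty(\Phi^{-1}(W))$ with $0\leq F\leq1$ satisfies
$F\leq f\circ\Phi$ for such an $f$, chosen equal to $1$ on $\Phi(\supp F)$. This
proves the formula for $\nu(W)$, and $W=\R^k$ gives the total mass.$\quad\Box$

\medskip
We need to apply $\zeta$ to unbounded functions. For a continuous $F:M\to\R$,
set $\theta_F(c)=\tau(\{F<c\})$. By the properties of $\tau$, this function is
non-decreasing, with limits $0$ at $-\infty$ and $1$ at $+\infty$. If $F-G$ is
bounded, we define the \emph{relative mean}
$$m(F,G)=\int_\R\big(\theta_G(c)-\theta_F(c)\big)\,dc.$$
If $a\leq F-G\leq b$, then $\theta_G(c-b)\leq\theta_F(c)\leq\theta_G(c-a)$.
Since $\int(\theta_G(c)-\theta_G(c-a))\,dc=a$, the integral converges
absolutely, and
\begin{equation}\label{mean}
\inf(F-G)\leq m(F,G)\leq\sup(F-G),\qquad m(F,H)=m(F,G)+m(G,H).
\end{equation}
For a bounded continuous function $g$, write $\bz(g)=m(g,0)$. The functional
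$\bz$ is positively homogeneous, and it is $1$-Lipschitz by (\ref{mean}). If
$0\leq g\leq1$ and $g$ vanishes on an open set $U$, then $\{g<c\}$ contains $U$
and $\{g>c\}$ is disjoint from $U$ for every $c>0$. Thus
\begin{equation}\label{tail}
\bz(g)\leq1-\tau(U),\qquad \bz(-g)\geq-(1-\tau(U)).
\end{equation}

Let us call a pair of smooth functions $(F_1,F_2)$ \emph{closable} if there are
smooth functions $A_1\geq0$, $A_2\geq0$ and $\rho$ such that, for all
$\delta>0$, the map
$$(F_1+\delta A_1,\ F_2+\delta A_2,\ \rho):M\to\R^3$$
is proper and has commuting components. This property is preserved by adding
constants and by composing with a symplectomorphism.

\begin{lem}\label{additive}
If $(F_1,F_2)$ and $(G_1,G_2)$ are closable and the differences $F_i-G_i$ are
bounded, then
$$m(F_1+F_2,G_1+G_2)=m(F_1,G_1)+m(F_2,G_2).$$
\end{lem}

\preuve Order $\R^2$ componentwise, and call $D\subset\R^2$ a \emph{lower set}
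if $x'\leq x\in D$ implies $x'\in D$. Let $\Phi=(F_1,F_2)$. We first construct a
probability measure $\nu$ on $\R^2$ such that
\begin{equation}\label{lower}
\nu(D)=\tau(\Phi^{-1}(D))\quad\text{for every open lower set }D.
\end{equation}
Put $\Phi_\delta=(F_1+\delta A_1,F_2+\delta A_2)$. By Lemma \ref{proper}, there
is a probability measure $\nu_\delta$ on $\R^2$ with
$\nu_\delta(W)=\tau(\Phi_\delta^{-1}(W))$ for all open $W$. The family
$(\nu_\delta)_{\delta\leq1}$ is tight, because the maps $\Phi_\delta$ are
uniformly bounded on each relatively compact open set. Let $\nu$ be a weak limit
along a sequence $\delta\to0$.

If $D$ is an open lower set, the sets $\Phi_\delta^{-1}(D)$ increase to
$\Phi^{-1}(D)$ as $\delta$ decreases to $0$. Hence
$\nu_\delta(D)\to\tau(\Phi^{-1}(D))$, and weak convergence gives
$\nu(D)\leq\tau(\Phi^{-1}(D))$. For $s>0$, the lower set $D_s=D-(s,s)$ has its
closure in $D$, so
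$$\tau(\Phi^{-1}(D_s))=\lim\nu_\delta(D_s)\leq\nu(\overline{D_s})\leq\nu(D).$$
The sets $D_s$ increase to $D$ as $s$ decreases to $0$, which proves
(\ref{lower}).

Let $\nu'$ be the measure associated in the same way with $\Psi=(G_1,G_2)$.
Adding constants to the $F_i$ changes both sides of the identity equally, so we
may assume $\Phi\geq\Psi$. Then $\nu(D)\leq\nu'(D)$ for all open lower sets $D$.
By Strassen's theorem \cite{S,KKO}, this inequality implies that there are
random vectors $X\geq Y$, on one probability space, with laws $\nu$ and $\nu'$.
For each of the three linear forms $\lambda=x_1$, $x_2$, $x_1+x_2$, the sets
$\{\lambda<c\}$ are open lower sets. Therefore, by Tonelli's theorem,
$$m(\lambda\circ\Phi,\lambda\circ\Psi)
=\int_\R\mathbb P\big(\lambda(Y)<c\leq\lambda(X)\big)\,dc
=\mathbb E\,\lambda(X-Y).$$
The right hand side is additive in $\lambda$.$\quad\Box$

\subsection{The derivative at a linear function}

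From now on $M=N\times\R^4$, with points $(y,z)$. A \emph{linear function} means
a linear function of $z$. The Poisson bracket is a non-degenerate form on the
four-dimensional space of linear functions. In linear symplectic coordinates we
write $z=(z_1,z_2)$ and $z_i=(q_i,p_i)$. Any two independent commuting linear
functions are $p_1$ and $p_2$ in suitable coordinates. We fix a smooth proper
function $\rho_N\geq0$ on $N$.

Choose once and for all an ultrafilter on $(0,1)$ converging to $0$. For a
linear function $\xi\neq0$ and a bounded continuous function $u$ on $M$, define
$$D_\xi(u)=\lim_{\eps\to0}\frac1\eps\,m(\xi+\eps u,\xi),$$
the limit being taken along the ultrafilter. By (\ref{mean}), it exists, and
\begin{equation}\label{monotone}
D_\xi(0)=0,\qquad \inf(u-v)\leq D_\xi(u)-D_\xi(v)\leq\sup(u-v).
\end{equation}

A \emph{wave of frequency} $\ell$ is a function
$$a(y)\cos\ell(z)+b(y)\sin\ell(z),$$
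where $\ell$ is linear and $a,b\in C_c^\infty(N)$. Let $\cS$ be the vector space
spanned by the waves and by the smooth functions of $z$ whose first and second
derivatives are bounded.

For $S\in\cS$, the $\R^4$-component of $X_S$ is bounded. Its $N$-component is
bounded too, and vanishes when $y$ is outside a compact set. So the flow of $S$
is complete. Moreover $\{\xi,S\}$ and $\{\{\xi,S\},S\}$ are bounded, hence
\begin{equation}\label{taylor}
\xi\circ\phi_S^\eps=\xi+\eps\{\xi,S\}+O(\eps^2)\quad\text{uniformly on }M.
\end{equation}
We set
$$E_\xi(S)=D_\xi(\{\xi,S\})
=\lim_{\eps\to0}\frac1\eps\,m(\xi\circ\phi_S^\eps,\xi),$$
where the second equality follows from (\ref{mean}) and (\ref{taylor}).

Finally, we say that a smooth function $g$ is \emph{adapted to} $\xi$ if, in
some linear symplectic coordinates with $\xi=p_1$, it is of one of the following
two types:
\begin{itemize}
\item a compactly supported function of $(y,z_2)\in N\times\R^2$;
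\item a function of $z_2$ alone, constant outside a compact subset of $\R^2$.
\end{itemize}
Such a $g$ commutes with a smooth proper function $\rho'$ on $N\times\R^2$. For
the first type, take $\rho'$ constant near $\supp g$. For the second, take
$\rho'=\rho_N(y)+\rho_2(z_2)$, where $\rho_2\geq0$ is proper and constant on a
large disc. Note also that $\{g,S\}$ is bounded for every $S\in\cS$.

\begin{lem}\label{equations}
Let $S\in\cS$.
\begin{enumerate}
\item[(a)] If $\xi_1$, $\xi_2$ are independent commuting linear functions, then
$$E_{\xi_1+\xi_2}(S)=E_{\xi_1}(S)+E_{\xi_2}(S).$$
\item[(b)] If $g$ is adapted to $\xi$, then
$$D_\xi(\{\xi,S\}+g)=E_\xi(S)+\bz(g).$$
In particular, $D_\xi(g)=\bz(g)$.
\end{enumerate}
\end{lem}

\preuve Write $\phi=\phi_S^\eps$.

(a) Choose coordinates with $\xi_i=p_i$. The pair $(p_1,p_2)$ is closable, with
$A_i=|z_i|^2$ and $\rho=\rho_N$. Hence so is $(p_1\circ\phi,p_2\circ\phi)$.
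Apply Lemma \ref{additive} to these two pairs, divide by $\eps$ and pass to the
limit.

(b) The pairs $(\xi,\eps g)$ and $(\xi,0)$ are closable, with $A_1=|z_1|^2$,
$A_2=0$ and $\rho=\rho'$. Lemma \ref{additive}, applied to their compositions
with $\phi$, gives
$$m\big((\xi+\eps g)\circ\phi,\ \xi\circ\phi\big)=\eps\,\bz(g\circ\phi).$$
Since $\{g,S\}$ is bounded, $g\circ\phi=g+O(\eps)$ uniformly. With
(\ref{taylor}) and (\ref{mean}), we obtain
$$m\big(\xi+\eps(\{\xi,S\}+g),\ \xi\big)
=m(\xi\circ\phi,\xi)+\eps\,\bz(g)+O(\eps^2).$$
Divide by $\eps$ and pass to the limit.$\quad\Box$

\subsection{Locality of the derivative}

Fix a linear function $\xi\neq0$. In this subsection, $c$ and $C$ denote
positive constants that depend only on $\xi$ and may change from line to line.
Put
$$\kappa(R)=1-\tau(N\times B_R),$$
which decreases to $0$ as $R\to\infty$.

By Lemma \ref{equations}(b), $D_\xi$ is almost insensitive to changes made far
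from the line $\R X_\xi$. Lemma \ref{equations}(a) lets us treat the remote
parts of that line as well.

\begin{lem}\label{far}
Let $T\in\cS$ be a function of $z$ which vanishes on $B_R$ and satisfies
$|dT|\leq A$. Then, for all $S\in\cS$,
$$|E_\xi(S+T)-E_\xi(S)|\leq CA\,\kappa(cR).$$
\end{lem}

\preuve Let $\eta\neq0$ be linear. Call an open cone in $\R^4\setminus\{0\}$
\emph{good for} $\eta$ if there are symplectic coordinates with $\eta=p_1$ in
which $|z_2|/|z|$ has a positive lower bound on the cone. Every vector
$v\notin\R X_\eta$ lies in such a cone. Indeed, the linear functions commuting
with $\eta$ are those that vanish on $X_\eta$. We can choose one of them which
is non-zero on $v$ and independent of $\eta$, and use it as $p_2$.

Write $\xi=\xi_1+\xi_2$, with $\xi_1,\xi_2$ independent and commuting. The
vectors $\pm X_\xi$ lie on neither of the lines $\R X_{\xi_i}$. By compactness
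of the unit sphere, $\R^4\setminus\{0\}$ is therefore covered by finitely many
open cones $\Gamma_j$, each of which is good for $\xi$, or good for both $\xi_1$
and $\xi_2$. Let $(\chi_j)$ be a subordinate smooth partition of unity,
homogeneous of degree $0$. These choices depend only on $\xi$.

Put $T_j=\chi_jT$. Since $|T(z)|\leq A|z|$ and $T$ vanishes near the origin, we
have $T_j\in\cS$ and $|dT_j|\leq CA$.

Suppose that $\Gamma_j$ is good for $\eta\in\{\xi,\xi_1,\xi_2\}$, and use the
corresponding coordinates. On $\supp T_j$ we have $|z_2|\geq cR$. Choose a
smooth $g(z_2)$ with values in $[0,1]$, equal to $1$ for $|z_2|\geq cR$ and to
$0$ for $|z_2|\leq cR/2$. It is adapted to $\eta$, and
$|\{\eta,T_j\}|\leq CAg$. By (\ref{monotone}) and Lemma \ref{equations}(b), for
every $S'\in\cS$,
$$CA\,\bz(-g)\leq E_\eta(S'+T_j)-E_\eta(S')\leq CA\,\bz(g).$$
After decreasing $c$, the function $g$ vanishes on $N\times B_{cR}$. So
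(\ref{tail}) gives
$$|E_\eta(S'+T_j)-E_\eta(S')|\leq CA\,\kappa(cR).$$
This estimate holds either for $\eta=\xi$, or for both $\xi_1$ and $\xi_2$. By
Lemma \ref{equations}(a), it holds for $\xi$ in all cases. It remains to add the
functions $T_j$ to $S$ one at a time.$\quad\Box$

\medskip
Choose a basis $\ell_1,\dots,\ell_4$ of the linear functions with
$\{\xi,\ell_i\}=1$ for all $i$. Let $w:\R\to[0,1]$ be smooth, equal to $0$ on
$[-1,1]$ and to $1$ outside $[-2,2]$. Set
$$W_R=\sum_{i=1}^4w(\ell_i/R),\qquad
T_R=\sum_{i=1}^4\int_0^{\ell_i}w(s/R)\,ds.$$
Then $W_R=\{\xi,T_R\}\geq0$, and $W_R\geq1$ when $z$ is outside a bounded set.
The function $T_R\in\cS$ vanishes on $B_{cR}$ and satisfies $|dT_R|\leq C$. By
Lemma \ref{far}, for every fixed $A\in\R$,
\begin{equation}\label{weight}
\sup_{S\in\cS}\ \big|D_\xi(\{\xi,S\}+AW_R)-D_\xi(\{\xi,S\})\big|
\longrightarrow0\quad\text{as }R\to\infty.
\end{equation}

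\begin{lem}\label{limit}
Let $u_k=\{\xi,S_k\}$, with $S_k\in\cS$, be a uniformly bounded sequence.
Suppose that it converges to $u$ uniformly on $N\times B_r$ for every $r$. Then
$D_\xi(u_k)\to D_\xi(u)$.
\end{lem}

\preuve Let $A$ bound all the $|u-u_k|$. For fixed $R$ we have
$|u-u_k|\leq\eps_k+AW_R$, where $\eps_k\to0$. By (\ref{monotone}),
$$D_\xi(u_k-AW_R)-\eps_k\leq D_\xi(u)\leq D_\xi(u_k+AW_R)+\eps_k.$$
Let $k\to\infty$, then $R\to\infty$, and use (\ref{weight}).$\quad\Box$

\subsection{Linearity of the derivative}

Call a finite family of linear functions \emph{generic} if no member commutes
with $\xi$, and if $\xi,\ell,\ell'$ are linearly independent for any two members
$\ell,\ell'$ with distinct indices. Generic families are dense among all
families of a given size.

\begin{lem}\label{waves}
If $u_1,\dots,u_k$ are waves whose frequencies form a generic family, then
$$D_\xi(u_1+\dots+u_k)=D_\xi(u_1)+\dots+D_\xi(u_k).$$
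\end{lem}

\preuve Let $\lambda_i$ be the frequency of $u_i$. Since
$\{\xi,\lambda_i\}\neq0$, we can write $u_i=\{\xi,S_i\}$, where $S_i$ is a wave
of the same frequency.

Fix $i\neq j$. The functions $\xi,\lambda_i,\lambda_j$ are independent, so there
is a linear function $\xi_1$ with
$$\{\xi_1,\xi\}=0,\qquad\{\xi_1,\lambda_j\}=0,\qquad
\{\xi_1,\lambda_i\}=\{\xi,\lambda_i\}.$$
Put $\xi_2=\xi-\xi_1$. It commutes with $\xi_1$ and with $\lambda_i$, but not
with $\lambda_j$. Since $\xi_1$ commutes with $\lambda_j$ but not with
$\lambda_i$, the functions $\xi_1$ and $\xi_2$ are independent. Thus
$E_\xi=E_{\xi_1}+E_{\xi_2}$, by Lemma \ref{equations}(a).

Now $\{\xi_1,S_j\}=0$, so $E_{\xi_1}(S)$ does not change when $S_j$ is added to
$S$. Likewise $E_{\xi_2}(S)$ does not change when $S_i$ is added. Hence, for
every $S\in\cS$,
$$E_\xi(S+S_i+S_j)-E_\xi(S+S_j)=E_\xi(S+S_i)-E_\xi(S).$$
Taking $i=k$ and successively $j=1,\dots,k-1$, we get
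$$E_\xi(S_1+\dots+S_k)-E_\xi(S_1+\dots+S_{k-1})=E_\xi(S_k).$$
The lemma follows by induction on $k$.$\quad\Box$

\begin{lem}\label{measure}
There is a Borel probability measure $\mu_\xi$ on $M$ such that
$\bz(g)\geq\int g\,d\mu_\xi$ for every $g\geq0$ adapted to $\xi$.
\end{lem}

\preuve Let $u\in C_c^\infty(M)$. Fourier inversion in $z$ gives
$$u(y,z)=\int\big(a_\ell(y)\cos\ell(z)+b_\ell(y)\sin\ell(z)\big)\,d\ell,$$
where $a_\ell,b_\ell\in C_c^\infty(N)$ are Lipschitz and rapidly decreasing in
$\ell$, uniformly in $y$. Let $u_k$ be a Riemann sum of this integral, over the
cubes of side $1/k$ in $[-k,k]^4$. For any choice of sample points, the $u_k$
are uniformly bounded and converge to $u$ uniformly on each $N\times B_r$.

Given a second function $v\in C_c^\infty(M)$, form Riemann sums $v_k$ in the
same way. Choose the sample points of $u_k$ and $v_k$ so that together they form
a generic family. Then $u_k$, $v_k$ and $u_k+v_k$ are of the form $\{\xi,S\}$
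with $S\in\cS$, and Lemma \ref{waves} gives
$D_\xi(u_k+v_k)=D_\xi(u_k)+D_\xi(v_k)$. By Lemma \ref{limit},
$$D_\xi(u+v)=D_\xi(u)+D_\xi(v).$$
In view of (\ref{monotone}), $D_\xi$ is thus a positive linear functional on
$C_c^\infty(M)$. It is given by a measure $\mu_\xi$ of mass at most $1$.

Let $g\geq0$ be adapted to $\xi$. For every $\chi\in C_c^\infty(M)$ with values
in $[0,1]$,
$$\bz(g)=D_\xi(g)\geq D_\xi(\chi g)=\int\chi g\,d\mu_\xi.$$
This gives the stated inequality.

It remains to compute the mass. Let $U\subset M$ be open and relatively compact.
Choose $g$ adapted to $\xi$, of the first type, with values in $[0,1]$ and equal
to $1$ on $U$. Applying (\ref{tail}) to $1-g$, we get $\bz(g)\geq\tau(U)$.
Choose $\chi(z)$ in $C_c^\infty(\R^4)$, with values in $[0,1]$ and equal to $1$
where $W_R<1$. Then $\chi g\in C_c^\infty(M)$ and $\chi g\geq g-W_R$. By Lemma
\ref{equations}(b) with $S=-T_R$,
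$$\mu_\xi(M)\geq D_\xi(\chi g)\geq D_\xi(g-W_R)=\bz(g)+D_\xi(-W_R).$$
The last term tends to $0$ as $R\to\infty$, by (\ref{weight}). Hence
$\mu_\xi(M)\geq\tau(U)$ for all $U$, and $\mu_\xi(M)=1$.$\quad\Box$

\subsection{Proof of theorem \ref{main}}\label{end}

Fix standard coordinates on $\R^4$, a Riemannian metric on $N$, and
$\delta>0$. We show that almost all the mass of $\zeta$ is carried by disjoint
sets of small diameter.

Every Borel probability measure on a Riemannian manifold gives mass greater than
$1-\delta$ to some finite disjoint union of compact sets of diameter less than
$\delta$. To see this, partition the manifold into small Borel sets and use
inner regularity. We apply this to the projection of $\mu_{p_1}$ to the
variables $(y,z_2)$, and to the projection of $\mu_{p_2}$ to the variable $z_1$.
Slightly enlarging the compact sets, we obtain smooth functions $g(y,z_2)$ and
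$f(z_1)$ with values in $[0,1]$. The support of each, in its own variables, is a
finite disjoint union of compact sets of diameter less than $\delta$, and
$$\int g\,d\mu_{p_1}>1-\delta,\qquad\int f\,d\mu_{p_2}>1-\delta.$$
The function $g$ is adapted to $p_1$, and $f$ is adapted to $p_2$. By Lemma
\ref{measure}, $\bz(g)>1-\delta$ and $\bz(f)>1-\delta$.

Put $h=fg\in C_c^\infty(M)$. Choose proper functions $\rho_1(z_1)$ and
$\rho'(y,z_2)$ which are constant near the supports of $f$ and $g$ respectively.
The map $\Phi=(f,g,\rho_1,\rho')$ is proper and has commuting components. Let
$\nu$ be the measure given by Lemma \ref{proper}. It is supported in the closed
set $\Phi(M)$, on which $x_1,x_2\in[0,1]$ and on which $x_1x_2$ agrees with a
function in $C_c^\infty(\R^4)$. Moreover $\theta_f(c)=\nu(\{x_1<c\})$, so that
$\bz(f)=\int x_1\,d\nu$, and similarly for $g$. Therefore
$$\zeta(h)=\int x_1x_2\,d\nu\geq\int(x_1+x_2-1)\,d\nu
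=\bz(f)+\bz(g)-1>1-2\delta.$$

The support of $h$ is a finite disjoint union of compact sets $K_i$ of diameter
less than $2\delta$. Write $h=\sum h_i$ with $\supp h_i=K_i$, and pick
$x_i\in K_i$. Choose $\chi_i\in C_c^\infty(M)$ with values in $[0,1]$ and equal
to $1$ near $K_i$, whose supports are disjoint and have diameter less than
$2\delta$. For $F\in C_c^\infty(M)$, set
$$F'=F+\sum_i\chi_i\,(F(x_i)-F).$$
Then $\|F'\|\leq\|F\|$ and $\|F'-F\|\leq2\delta\,\mathrm{Lip}(F)$. The function
$F'$ is locally constant near $\supp h$, so it commutes with $h$. Hence
$$\zeta(F')=\zeta(F'h)+\zeta(F'(1-h))
=\sum_iF(x_i)\zeta(h_i)+\zeta(F'(1-h)).$$
Let $\chi\in C_c^\infty(M)$ have values in $[0,1]$ and equal $1$ near the
supports of $F'$ and $h$. Then $|F'(1-h)|\leq\|F\|(\chi-h)$, and
$\zeta(\chi-h)=\zeta(\chi)-\zeta(h)<2\delta$. With (\ref{lip}), we conclude that
$$\Big|\zeta(F)-\sum_iF(x_i)\zeta(h_i)\Big|
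\leq2\delta\,\big(\mathrm{Lip}(F)+\|F\|\big).$$
The points $x_i$ and the functions $h_i$ do not depend on $F$. Letting
$\delta\to0$, we see that $\zeta$ is a pointwise limit of linear functionals. It
is therefore linear and, being positive, it is given by a measure.$\quad\Box$

\medskip
Corollary \ref{flat} is the case $N=\R^{2n-4}$.

\subsection{Proof of theorem \ref{local}}

Suppose that the statement fails for some $n$ and $\eps$. For each integer
$k\geq2$, let $\zeta_k$ be a quasi-state on $B_k$ for which no suitable measure
exists. For $F\in C_c^\infty(\R^{2n})$, the numbers $\zeta_k(F)$ are defined for
large $k$ and bounded by $\|F\|$. Let $\zeta(F)$ be their limit along a
non-principal ultrafilter. The three conditions of Definition \ref{def} pass to
the limit. By Corollary \ref{flat}, $\zeta$ is given by a measure $\mu$.

The smooth $1$-Lipschitz functions supported in $B_1$ form a totally bounded set
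for the uniform norm. The functionals $\zeta_k$ and $\zeta$ are $1$-Lipschitz by
(\ref{lip}). So the convergence along the ultrafilter is uniform on this set,
and $\mu$ is suitable for some $\zeta_k$. This is a contradiction.$\quad\Box$

\medskip
\noindent\textit{Proof of Corollary \ref{simple}:} Let $\zeta$ be
dispersion-free. For any $F$, the measure of Lemma \ref{proper} for $\Phi=F$ has
zero variance, so it is the Dirac mass at $\zeta(F)$. Consequently,
\begin{equation}\label{one}
\zeta(F)\neq0\quad\text{implies}\quad\tau(\{F\neq0\})=1.
\end{equation}

Fix $\chi\in C_c^\infty(B_1)$ with values in $[0,1]$ and equal to $1$ on
$B_{1/2}$. Write $\chi=\chi_1+\dots+\chi_k$, where each $\chi_i$ is smooth and
supported both in $B_1$ and in a ball of radius $1/4$ centered in $B_1$. Let $L$
be a common Lipschitz constant of all these functions. Let $R\geq2$ be given by
Theorem \ref{local} for $\eps=1/(2L(k+1))$. Every quasi-state $\zeta'$ on $B_R$
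then satisfies
$$\Big|\zeta'(\chi)-\sum_i\zeta'(\chi_i)\Big|\leq\frac12.$$
In particular, $\zeta'(\chi)=1$ forces $\zeta'(\chi_i)\neq0$ for some $i$.

Suppose that a Darboux chart of $M$ contains the ball $B(z,2Rr)$, and that
$\tau(B(z,r))=1$. Restrict $\zeta$ to $B(z,2Rr)$ and rescale this ball to $B_R$.
The preceding paragraph and (\ref{one}) give a point $z'$ with $|z'-z|\leq2r$
and $\tau(B(z',r/2))=1$. Since $B(z',Rr)\subset B(z,2Rr)$, we can repeat the
argument with $z'$ and $r/2$, and so on. The centers converge to a point $x$,
and every neighborhood of $x$ has $\tau=1$.

If $F$ vanishes near $x$, then $\tau(\{F\neq0\})=0$, so $\zeta(F)=0$ by
(\ref{one}). Constants commute with all functions, so $\zeta(F)=F(x)$ when $F$
is constant near $x$. By (\ref{lip}), the same holds for all $F$.

Finally, since $M$ is compact, there is $r_0>0$ such that every set of diameter
less than $r_0$ lies in a ball $B(z,r)$ of a Darboux chart containing
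$B(z,2Rr)$. If $\zeta(F)\neq0$ for some $F$ supported in such a set, then
$\tau(B(z,r))=1$ by (\ref{one}), and $\zeta$ is the evaluation at a
point.$\quad\Box$

\appendix

\section{Non-linear examples on the plane and on balls}\label{examples}

The two examples below are known. In each, the quasi-state has mass $1$ but
vanishes on all functions with sufficiently small support. By a partition of
unity, it cannot be linear.

\medskip\noindent\textit{The plane.}
Fix three distinct points of $S^2$. Aarnes \cite{A} constructed a
dispersion-free quasi-state for which a closed disc carries the full mass if it
contains at least two of the points, and no mass otherwise. On a surface, such
functionals are linear on Poisson commuting pairs \cite{EP1}, and commutativity
does not depend on the area form. Removing a fourth point, we get a non-linear
symplectic quasi-state on $\R^2$. The three points may be taken arbitrarily
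close together, so Theorem \ref{local} and Corollary \ref{simple} also fail in
dimension two.

\medskip\noindent\textit{The ball.}
The quasi-state of Entov and Polterovich on $\CP^n$ vanishes on functions with
displaceable support. It takes the value $1$ on any function with values in
$[0,1]$ which equals $1$ near the Clifford torus \cite{BEP,EP1}. This torus lies
in $\CP^n\setminus\CP^{n-1}$, which is symplectomorphic to an open ball.
Restricting and rescaling, we obtain a non-linear symplectic quasi-state on
$B_R\subset\R^{2n}$ for every $n$ and $R$. By Corollary \ref{flat}, none of them
extends to a symplectic quasi-state on $\R^{2n}$ when $n\geq2$.

\end{document}
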